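\documentclass[a4paper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Permuting in Place in a Single Pass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An array of length $n$ is to be rearranged, with little extra storage, according to a permutation $\pi$ that can be evaluated but not modified. Since the work of Fich, Munro and Poblete [FOCS 1990, SICOMP 1995], the best published bound for this problem has been $\Oh(n\log n)$. This remains so if one counts only the evaluations of $\pi$, allows randomisation, and grants $n^{0.99}$ bits of extra space.

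We show that the logarithmic factor is not inherent. We give a Las Vegas algorithm using $\Oh(\log^3 n)$ bits that, for every $\pi$, with probability $1-o(1)$ evaluates each $\pi(x)$ \emph{exactly once} and makes $\Oh(n)$ swaps. Its expected number of evaluations is $n+o(n)$, which is optimal including the leading constant. From it we obtain expected running time $\Oh(n\log\log\log n)$ with $\Oh(\log^3 n)$ bits, and $\Oh_\eps(n)$ with $\Oh_\eps(n^\eps)$ bits for any $\eps>0$. If a polylogarithmic string of random bits is available in read-only memory, then $\Oh(\log n)$ writable bits suffice for expected time $\Oh(n(\log\log n)^2)$.
\end{abstract}

\section{Introduction}

Moving the entries of an array to prescribed positions is a step in many algorithms. It completes a sort that was carried out on pointers, reorders the input of a fast Fourier transform, and transposes a matrix. Formally, we have an array of $n$ items and a permutation $\pi$, and the item in cell $x$ should end up in cell $\pi(x)$. With one spare bit per cell this takes linear time: we shift the items along each cycle of $\pi$ and mark the cells that have been handled. The problem becomes interesting when there is no room for the marks, and $\pi$ cannot hold them either, because it is read-only or computed on demand.

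The established substitute for the marks is to designate one element of each cycle as its \emph{leader}, and to test every element by walking forward from it. If the leader is the minimum of the cycle, the tests take quadratic time in the worst case and $\Theta(n\log n)$ time on average~\cite{Knuth71}. Fich, Munro and Poblete~\cite{FichMP95} found a choice of leaders, based on a hierarchy of local minima, that gives $\Oh(n\log n)$ worst-case time with $\Oh(\log^2 n)$ bits. Dudek, Gawrychowski and Pokorski~\cite{DudekGP21} lowered the space to $\Oh_\eps(\log n)$ bits at the cost of $\Oh_\eps(n^{1+\eps})$ time. We call an algorithm in-place if it uses polylogarithmic extra space and, following them, strictly in-place if it uses $\Oh(\log n)$ bits.

Is a logarithmic slowdown the unavoidable price of having no marks? We show that it is not. An in-place algorithm can do the job while reading every value of $\pi$ once, just as the algorithm with $n$ spare bits does.

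\subparagraph*{Previous and related work.}
Choosing leaders by hash values gives $\Oh(n\log n)$ expected time with $\Oh(\log n)$ bits, see~\cite{Guspiel,DudekGP21}. Fich et al.\ also gave a trade-off of $\Oh(n^2/b)$ time with $b+\Oh(\log n)$ bits, which beats $n\log n$ only when $b$ exceeds $n/\log n$. Keller~\cite{Keller02} studied a heuristic that speeds up the search for leaders. When $\pi$ is writable, the related task of replacing it with its inverse has been considered in~\cite{ElZeinMR16,Guspiel,DudekGP21}. We know of no published algorithm that permutes an array with $o(n\log n)$ evaluations of an arbitrary read-only $\pi$ and $n^{1-\Omega(1)}$ bits. Table~\ref{tab} compares the bounds.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
 & Evaluations of $\pi$ & Time & Bits\\
\hline
Marking & $n$ & $\Oh(n)$ & $\Oh(n)$\\
Hashing & $\Oh(n\log n)$ & $\Oh(n\log n)$ & $\Oh(\log n)$\\
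Fich et al.~\cite{FichMP95} & $\Oh(n^2/b)$ & $\Oh(n^2/b)$ & $b+\Oh(\log n)$\\
Fich et al.~\cite{FichMP95} & $\Oh(n\log n)$ & $\Oh(n\log n)$ & $\Oh(\log^2 n)$\\
Dudek et al.~\cite{DudekGP21} & $\Oh_\eps(n^{1+\eps})$ & $\Oh_\eps(n^{1+\eps})$ & $\Oh_\eps(\log n)$\\
\hline
Theorems~\ref{thm:pass} and~\ref{thm:batch} & $n+o(n)$ & $\Oh(n(\log\log n)^4)$ & $\Oh(\log^3 n)$\\
Theorem~\ref{thm:linear} & $n+o(n)$ & $\Oh_\eps(n)$ & $\Oh_\eps(n^\eps)$\\
Theorem~\ref{thm:fast} & $\Oh(n\log\log\log n)$ & $\Oh(n\log\log\log n)$ & $\Oh(\log^3 n)$\\
Theorem~\ref{thm:strict} & $\Oh(n(\log\log n)^2)$ & $\Oh(n(\log\log n)^2)$ & $\Oh(\log n)^{*}$\\
\hline
\end{tabular}
\caption{Algorithms for permuting an array. Evaluations and time are in expectation for hashing and for this work. The starred bound does not count a read-only string of $\log^{\Oh(1)}n$ random bits.}
\label{tab}
\end{table}

\subparagraph*{Our contribution.}
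Our main result is a Las Vegas algorithm with $\Oh(\log^3 n)$ bits of extra space, including all stored randomness, that makes $n+o(n)$ evaluations of $\pi$ and $\Oh(n)$ swaps in expectation. Since $n-1$ evaluations are necessary, this settles the randomised query complexity of permuting in place. The algorithm never inspects the items. We then bring the total running time down to $\Oh(n\log\log\log n)$ in the same space, and to linear with $n^\eps$ bits. Finally, we show that $\Oh(n(\log\log n)^2)$ time is possible strictly in place if the random seed is kept in read-only memory. We do not know how to remove that assumption, how to derandomise the algorithms, or how to reach linear total time in polylogarithmic space.

\subparagraph*{Techniques and roadmap.}
We never find the cycles of $\pi$. Instead, we pick a random permutation $\rho$ that is easy to undo, rearrange the array according to $\sigma=\rho\circ\pi$, and then undo $\rho$. For a uniformly random $\rho$, the permutation $\sigma$ has only about $\ln n$ cycles. Two obstacles remain: we cannot store such a $\rho$, and we still have to locate the cycles, some of which are very short.

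One hierarchy overcomes both. We take prefixes $E_0\supset E_1\supset\cdots$ of halving sizes, and let $\rho$ be a product of independent, almost $\Oh(\log n)$-wise independent permutations, one on each prefix. Although a walk along $\sigma$ may read all of $\rho$, the cycles that meet $E_i$ and miss $E_{i+1}$ are governed by short walks in the $i$-th factor alone. It follows that they contain only $\Oh(1)$ elements of $E_i$ in expectation. Once the cycles meeting $E_{i+1}$ have been traversed, these are the only unvisited elements of $E_i$, and we read them off a few running sums. This is Section~\ref{sec:pass}. In Section~\ref{sec:time} we reduce the time spent on evaluating $\rho$, and in Section~\ref{sec:space} we reduce the writable space.

Several ingredients come from other settings. Recovering a few missing elements from power sums is standard~\cite{MinskyTZ03,EppsteinG11}. Garg and Schneider~\cite{GargS19} used it together with a random matching in the mirror game. Feige~\cite{Feige19} applied it there to sets of doubling sizes, much as we do, with the matching supplied by a random oracle. Chen, Jin, Williams and Wu~\cite{ChenJWW22} and Lyu and Zhu~\cite{LyuZ23} used logarithmically many layers of bounded independence to imitate long walks of a random function, and their construction inspired ours. What is new is the reduction of permuting to a permutation with few cycles, and a product of permutations that has a short seed and controls \emph{all} cycles of $\rho\circ\pi$. Appendices~\ref{app:layer} and~\ref{app:contract} prove two auxiliary lemmas by known methods, in the form that we need.

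\section{Preliminaries}

We write $[n]=\{0,\ldots,n-1\}$, take logarithms to base $2$, and assume that $n$ exceeds a suitable constant. We make no attempt to optimise constants. The model is the word RAM with $\Theta(\log n)$-bit words, in which arithmetic and drawing a random word take constant time. Except in Section~\ref{sec:space}, random bits that are needed again must be stored and count towards the space. A \emph{query} returns $\pi(x)$ for a given $x\in[n]$, and a \emph{swap} exchanges the items in two cells. Both take constant time, and the array is not accessed in any other way.

All our algorithms are Las Vegas: $\pi$ is arbitrary but fixed, and the result is always correct. Such an algorithm needs $n-1$ queries, because two values that were not queried could be exchanged. We will repeat independent attempts until one succeeds. If each succeeds with probability at least $1/2$, then by Wald's identity the expected total cost is at most twice the expected cost of one attempt.

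To \emph{apply} a permutation $\sigma$ is to move the item in every cell $x$ to cell $\sigma(x)$. Applying $\alpha$ and then $\beta$ applies $\beta\circ\alpha$. To \emph{rotate} distinct cells $x_0,\ldots,x_s$ is to apply the cycle $(x_0\;x_1\cdots x_s)$. This is done by swapping $x_0$ with $x_1,x_2,\ldots,x_s$ in turn. Swapping $x_{j-1}$ with $x_j$ for $j=1,\ldots,s$ applies the inverse cycle. Thus a rotation can be performed, or undone, in one forward walk with $\Oh(1)$ words.

\begin{definition}
Let $\sigma$ be a permutation and $E$ a subset of its domain. The \emph{induced permutation} $\sigma_E$ maps $x\in E$ to the first element of $E$ among $\sigma(x),\sigma^2(x),\ldots$. If this element is $\sigma^{s}(x)$, then $x,\sigma(x),\ldots,\sigma^{s-1}(x)$ is the \emph{$E$-segment} of $x$.
\end{definition}

\begin{observation}\label{obs:segments}
The $E$-segments partition the cycles of $\sigma$ that meet $E$. We can apply $\sigma$ on these cycles by rotating all $E$-segments and then applying $\sigma_E$.
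\end{observation}

Indeed, rotating the segment of $x$ delivers all its items except the last one. That item is now in cell $x$, and its destination is $\sigma_E(x)$.

We fix a prime $p$ with $n<p\le 2n$. Trial division of random candidates finds one in expected $\Oh(\sqrt n\log n)$ time. A \emph{random polynomial with $k$ coefficients} is a uniformly random polynomial of degree less than $k$ over $\F_p$, whose values we identify with $[p]$. Its values at any $k$ distinct points are independent and uniform.

\section{Permuting in a single pass}\label{sec:pass}

We first describe the factors of $\rho$, then analyse the cycles of $\rho\circ\pi$, and then give the algorithm.

\begin{definition}
A random function $f:[q]\to[q]$ is \emph{$(k,\delta)$-uniform} if every event that prescribes at most $k$ values of $f$ has probability at least $1-\delta$ times its probability for a uniformly random function. A $(k,\delta)$-uniform permutation is defined in the same way, by comparison with a uniformly random permutation.
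\end{definition}

\begin{observation}\label{obs:adaptive}
Suppose that an event can be decided by at most $k$ adaptively chosen evaluations, and has probability $P$ in the uniformly random case. In the $(k,\delta)$-uniform case its probability lies between $(1-\delta)P$ and $P+\delta$.
\end{observation}

The lower bound follows by summing over the leaves of the decision tree, and the upper bound by doing the same for the complement. The next lemma is proved in Appendix~\ref{app:layer}.

\begin{lemma}\label{lem:layer}
Let $m$ exceed an absolute constant, let $c$ be an integer with $3\le c\le 3\log m$, and put $\ell=\lceil c\log m\rceil$ and $q=\lfloor\sqrt m\rfloor$. From $24c$ independent $(c\ell,2c\ell/q)$-uniform functions $[q]\to[q]$, called \emph{round functions}, one can build a $(c\ell,m^{-c})$-uniform permutation of $[m]$ with the following properties.
\begin{enumerate}
\item It can be evaluated at a point in $\Oh(c)$ time plus at most one evaluation of each round function, in a fixed order.
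\item Its inverse can be applied to the array with $\Oh(cm)$ swaps and time plus $q$ evaluations of each round function.
\end{enumerate}
Both operations use $\Oh(1)$ words besides the round functions.
\end{lemma}

The parameter $c$ equals $3$ until Section~\ref{sec:space}, where it will be $\lceil 2\log\log n\rceil$. The definitions below and Lemmas~\ref{lem:local} and~\ref{lem:stragglers} cover both values.

Let $t=\lceil\log n\rceil$, $n_i=\lceil n/2^i\rceil$ and $E_i=[n_i]$. Let $h\le t$ be the first index with $n_h\le t$. The \emph{levels} are the sets $D_i=E_i\setminus E_{i+1}$ for $i<h$, and $D_h=E_h$. For $i<h$ we have $|D_i|\le n_i/2\le n_{i+1}$.

For each $i<h$, the \emph{layer} $\rho_i$ is an independent permutation of $E_i$ given by Lemma~\ref{lem:layer} with $m=n_i$, extended by the identity outside $E_i$. Its round functions are random polynomials with $k=c\lceil c\log n\rceil$ coefficients, whose values are reduced modulo $q$. As $q^2<p$, each residue has probability at least $\lfloor p/q\rfloor/p\ge(1-1/q)/q$, so these functions are $(c\ell,c\ell/q)$-uniform. Define
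\[
\sigma^{(i)}=\rho_{i-1}\circ\cdots\circ\rho_0\circ\pi,\qquad \sigma=\sigma^{(h)},\qquad \tau_i=\bigl(\sigma^{(i)}\bigr)_{E_i}.
\]
Note that $\tau_i$ is independent of $\rho_i$.

To evaluate $\sigma(x)$, we query $\pi(x)$ and pass the answer through $\rho_0,\rho_1,\ldots$. We stop before $\rho_i$ if the current value is outside $E_i$, since all remaining layers fix it. As $\sigma^{(i)}$ is a permutation, exactly $n_i$ arguments reach $\rho_i$. Hence evaluating $\sigma$ everywhere takes $n$ queries and $\sum_{i<h} n_i=\Oh(n)$ evaluations of layers.

\begin{definition}
Let $i<h$ and $\ell=\lceil c\log n_i\rceil$. An element $x\in D_i$ is a \emph{straggler} if its cycle in $\sigma$ does not meet $E_{i+1}$. It is \emph{slow} if none of its first $\ell$ iterates under $\rho_i\circ\tau_i$ belongs to $E_{i+1}\cup\{x\}$.
\end{definition}

Every cycle of $\sigma$ that misses $E_h$ contains a straggler, namely its minimum. The following lemma shows that the layers after $\rho_i$ have no influence on the stragglers in $D_i$.

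\begin{lemma}\label{lem:local}
Let $i<h$ and $x\in D_i$. The sequences of iterates of $x$ under $\sigma_{E_i}$ and under $\rho_i\circ\tau_i$ enter $E_{i+1}$ at the same step, if at all, and agree before that step.
\end{lemma}
\begin{proof}
The layer $\rho_i$ permutes $E_i$ and fixes everything else. So the walks from any $y\in E_i$ along $\sigma^{(i)}$ and along $\sigma^{(i+1)}$ agree until they return to $E_i$, the first at $\tau_i(y)$ and the second at $\rho_i(\tau_i(y))$. Thus $\sigma^{(i+1)}$ induces $\rho_i\circ\tau_i$ on $E_i$. Similarly, the product of the later layers permutes $E_{i+1}$ and fixes everything else. So the walks from $x$ along $\sigma^{(i+1)}$ and along $\sigma$ enter $E_{i+1}$ at the same step and agree before it.
\end{proof}

\begin{lemma}\label{lem:stragglers}
Let $i<h$ and $m=n_i$.
\begin{enumerate}
\item Each $x\in D_i$ is slow with probability at most $2m^{-c}$.
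\item For $1\le j\le c$, any $j$ distinct elements of $D_i$ are all stragglers with probability at most $2\cdot j!/|D_i|^j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\rho_0,\ldots,\rho_{i-1}$, and hence $\tau_i$. If $\rho_i$ were a uniformly random permutation of $E_i$, then so would be $\theta=\rho_i\circ\tau_i$. We bound two probabilities in that case and transfer the bounds by Observation~\ref{obs:adaptive}.

Whether $x$ is slow can be decided with $\ell$ evaluations of $\rho_i$. Let $\theta$ be uniform, and reveal the iterates of $x$ one by one. As long as they avoid $E_{i+1}\cup\{x\}$, the next one is uniform among the values not yet revealed as images. These include all of $E_{i+1}$, so it lies in $E_{i+1}$ with probability at least $1/2$. Hence $x$ is slow with probability at most $2^{-\ell}\le m^{-c}$. Observation~\ref{obs:adaptive} adds $m^{-c}$, which proves the first claim.

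Let $X\subseteq D_i$ have size $j$. Let $\mathcal R$ be the event that every $x\in X$ returns to itself within $\ell$ steps of $\theta$ without meeting $E_{i+1}$. It can be decided with $j\ell\le c\ell$ evaluations of $\rho_i$. It implies that the permutation induced by $\theta$ on $E_{i+1}\cup X$ maps $X$ to itself. A uniform permutation induces a uniform permutation on every subset, because deleting a fixed element from the cycle notation of the permutations of an $s$-element set is an $s$-to-one map. Therefore
\[
\Pr[\mathcal R]\le\binom{n_{i+1}+j}{j}^{-1}+m^{-c}\le\frac{j!}{|D_i|^j}+m^{-c}.
\]
By Lemma~\ref{lem:local}, if all elements of $X$ are stragglers, then $\mathcal R$ holds or one of them is slow. The probability in question is thus at most $j!/|D_i|^j+(2j+1)m^{-c}$. Since $j\le c$ and $c\ge3$, the second term is at most $2^j j!/m^j\le j!/|D_i|^j$.
\end{proof}

In particular, each level has at most $2$ stragglers in expectation, so the expected number of cycles of $\sigma$ is at most $n_h+2h\le 3t$.

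We now turn to finding these cycles. Split every level into \emph{buckets} according to the residue modulo $t$. An element is \emph{visited} once a rotation has passed through it. For each bucket $B$ we maintain the number $s_0(B)$ of its unvisited elements, their sum $s_1(B)$, and the sum of their squares $s_2(B)$. If $s_0=1$, the unvisited element is $s_1$. If $s_0=2$, the larger one is $(s_1+\sqrt{2s_2-s_1^2})/2$. One attempt at applying $\pi$ is shown in Algorithm~\ref{alg}.

\begin{algorithm}[h]
\begin{algorithmic}[1]
\Function{Attempt}{}
  \State Draw $\rho_0,\ldots,\rho_{h-1}$ and initialise the buckets with all elements unvisited \label{li:init}
  \For{$i=h,h-1,\ldots,0$} \label{li:loop}
    \For{every bucket $B\subseteq D_i$}
      \If{$s_0(B)>2$}
        \State Undo the rotations of all recorded cycles and \Return failure
      \EndIf
      \While{$s_0(B)>0$}
        \State Compute an unvisited $x\in B$ from $s_0(B),s_1(B),s_2(B)$ and record it
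        \State Rotate the cycle of $x$ in $\sigma$, updating the bucket of each of its elements
      \EndWhile
    \EndFor
  \EndFor
  \For{$i=h-1,h-2,\ldots,0$} apply $\rho_i^{-1}$
  \EndFor
  \State \Return success
\EndFunction
\end{algorithmic}
\caption{Applies $\pi$, or fails and leaves the array unchanged.}
\label{alg}
\end{algorithm}

\begin{theorem}\label{thm:pass}
There is a Las Vegas algorithm that permutes an array of length $n$ using $\Oh(\log^3 n)$ bits of extra space. For every $\pi$, with probability at least $1-2/\log n$ it queries each $\pi(x)$ exactly once and makes $\Oh(n)$ swaps. In expectation it makes $n+\Oh(n/\log n)$ queries and $\Oh(n)$ swaps.
\end{theorem}
\begin{proof}
We repeat Algorithm~\ref{alg} until it succeeds. Every rotation starts at an unvisited element, so no cycle is rotated twice. A failed attempt restores the array after querying each value at most twice. A successful attempt empties all buckets, so it applies $\sigma$ and queries each value exactly once. Its last loop turns the overall effect into $\rho_0^{-1}\circ\cdots\circ\rho_{h-1}^{-1}\circ\sigma=\pi$. In both cases there are $\Oh(n)$ swaps.

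A bucket of $D_h$ has at most one element and cannot cause a failure. When the algorithm reaches a level $i<h$, all of $E_{i+1}$ has been visited, and hence so has every cycle that meets it. All unvisited elements of $D_i$ are therefore stragglers, and a failure requires three stragglers in one bucket. As $D_i$ is an interval, each of its elements shares its bucket with fewer than $|D_i|/t$ others. So at most $|D_i|^3/(6t^2)$ triples lie within a bucket. By Lemma~\ref{lem:stragglers}, each consists of stragglers with probability at most $12/|D_i|^3$. An attempt thus fails with probability at most $2h/t^2\le 2/t$, which gives the stated bounds on queries and swaps.

We store $72h$ polynomials with $k=\Oh(\log n)$ coefficients each. We also store three counters and at most two recorded elements for each of the $\Oh(\log^2 n)$ buckets. This is $\Oh(\log^2 n)$ words.
\end{proof}

The swaps express $\pi$ as a product of transpositions, so counting them gives the following.

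\begin{corollary}
The sign of a permutation on $n$ elements can be computed by a Las Vegas algorithm with $\Oh(\log^3 n)$ bits and $n+\Oh(n/\log n)$ expected queries.
\end{corollary}

\section{Permuting in smaller time}\label{sec:time}

The bucket of an element of $D_i$ can be found in $\Oh(i+1)$ time by comparing the element with $n_1,n_2,\ldots$, which sums to $\Oh(n)$. So an attempt takes $\Oh(n)$ expected time apart from $\Oh(n)$ evaluations of round functions. With Horner's rule these cost $\Oh(n\log n)$ in total. In this section we make them cheaper. If $n^\eps$ bits are available, two-level polynomial hashing in the style of Dietzfelbinger and Meyer auf der Heide~\cite{DietzfelbingerM90} is enough.

\begin{theorem}\label{thm:linear}
For every $\eps>0$, an array of length $n$ can be permuted in $\Oh_\eps(n)$ expected time using $\Oh_\eps(n^\eps)$ bits of extra space and $n+o(n)$ expected queries.
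\end{theorem}
\begin{proof}
Assume that $\eps\le1$, and let $b=\lceil n^{\eps/2}\rceil$ and $d=\lceil 8/\eps\rceil$. For each round function draw independent random polynomials $g,g_0,\ldots,g_{b-1}$ with $d$ coefficients, and put
\[
f(u)=g_{g(u)\bmod b}(u)\bmod q .
\]
Fix at most $c\ell\le k$ arguments. For $n$ large enough in terms of $\eps$ we have $2k\le\sqrt b$. The probability that some $d$ of the arguments select the same $g_j$ is then at most $b\binom kd(2/b)^d\le b^{1-d/2}\le1/n$. If this does not happen, the values before the reduction modulo $q$ are independent and uniform. So $f$ is $(c\ell,c\ell/q+1/n)$-uniform, which suffices for Lemma~\ref{lem:layer}. An evaluation takes $\Oh(d)$ time, and all round functions together occupy $\Oh(bd\log^2 n)$ bits.
\end{proof}

In polylogarithmic space we instead follow many parts of the cycles at once, and evaluate the polynomials in batches. We use the classical fact that a polynomial with $k$ coefficients over any field can be evaluated at $k$ given points with $\Oh(k\log^3 k)$ field operations, and hence within that many words~\cite[Chapters 8 and 10]{GathenG13}.

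\begin{theorem}\label{thm:batch}
The guarantees of Theorem~\ref{thm:pass} can be achieved together with expected running time $\Oh(n(\log\log n)^4)$.
\end{theorem}
\begin{proof}
We insert a new phase between lines~\ref{li:init} and~\ref{li:loop} of Algorithm~\ref{alg}. Draw $k^2$ independent uniform samples from $[n]$, and store their set $M$ in sorted order. Start a \emph{walker} at every $x\in M$. It rotates the $M$-segment of $x$ in $\sigma$, updates the buckets of the elements of this segment, and finally stores $\sigma_M(x)$. The segments are disjoint, so the walkers do not interfere. When all have finished, apply $\sigma_M$ using the stored table, and record one element of each of its cycles. By Observation~\ref{obs:segments}, this rotates exactly the cycles of $\sigma$ that meet $M$, with one query per element. The phase uses $\Oh(k^2)$ words. The rest of the attempt and its analysis are unchanged.

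It remains to bound the time. The layers $\rho_i$ with $i\ge\log k$ are always evaluated by Horner's rule, at a total cost of $\sum_{i\ge\log k}\Oh(n_ik)=\Oh(n)$. The other layers have $\Oh(\log k)$ round functions altogether. We let the walkers move in lockstep, and in each step we evaluate these round functions one after another, each in batches of $k$ arguments. A step with $a$ active walkers then takes $\Oh((a+k)\log^4k)$ time, including the binary searches in $M$.

Let $L$ be the length of the longest $M$-segment, and let $U$ be the total length of the cycles that miss $M$. On those cycles the main loop uses Horner's rule for all layers. Excluding the undoing after a failure, the attempt takes time
\[
\Oh\bigl((n+Lk)\log^4k+Uk\log k\bigr).
\]
Fix $\sigma$ and let $s=\lceil n/k\rceil$. The segment of a sample has more than $s$ elements only if the other samples miss $s$ specified elements. This has probability at most $(1-1/k)^{k^2-1}\le e^{-k/2}$. Hence $\Ex[L]\le s+nk^2e^{-k/2}=\Oh(n/k)$. A cycle of length $r$ contributes at most $re^{-rk^2/n}\le n/k^2$ to the expectation of $U$. There are at most $3t=\Oh(k)$ cycles in expectation, so $\Ex[U]=\Oh(n/k)$.

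Finally, undoing takes $\Oh(n\log n)$ time and happens with probability at most $2/\log n$. The expected time of an attempt is therefore $\Oh(n\log^4k)$, where $k=\Oh(\log n)$.
\end{proof}

We can trade a few more queries for less computation by shrinking the instance first. The next lemma is proved in Appendix~\ref{app:contract}.

\begin{lemma}\label{lem:contract}
Let $2\le K\le n$ and $N=\lceil n/K\rceil$. With $\Oh(n\log K)$ expected time, at most $n$ swaps and $\Oh(\log n)$ bits, applying $\pi$ can be reduced to applying a permutation $\pi'$ of $[N]$ to $N$ of the cells. A swap of these cells takes constant time, and querying every value of $\pi'$ once takes $\Oh(n)$ time in total.
\end{lemma}

\begin{theorem}\label{thm:fast}
An array of length $n$ can be permuted in $\Oh(n\log\log\log n)$ expected time, with $n+o(n)$ expected swaps, using $\Oh(\log^3n)$ bits of extra space.
\end{theorem}
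\begin{proof}
Use Lemma~\ref{lem:contract} with $K=\lceil(\log\log n)^4\rceil$, and apply $\pi'$ by Theorem~\ref{thm:batch}. An attempt queries each value of $\pi'$ at most twice, so its queries take $\Oh(n)$ time. The expected time is $\Oh(n\log K+N(\log\log n)^4)=\Oh(n\log\log\log n)$, and the expected number of swaps is at most $n+\Oh(N)$.
\end{proof}

\section{Permuting in smaller space}\label{sec:space}

Our algorithms need more than $\Oh(\log n)$ bits to store the layers and to recover the stragglers. In this section we show that the second need can be removed at a small cost in time. The algorithm may toss coins as before. In addition, it has read-only access to a string of $\log^{\Oh(1)}n$ random bits, which is not charged to its space. This is the random oracle model of~\cite{BeameCM13} with a very short oracle.

We first use Lemma~\ref{lem:contract} with $K=\lceil\log^2n\rceil$. We then construct $\sigma$ as in Section~\ref{sec:pass}, with $\pi'$ and $N$ in place of $\pi$ and $n$, and with $c=\lceil2\log\log N\rceil$. The coefficients of the round functions are read from the random string. One evaluation of a layer, including the computation of its $q$, takes $\Oh(1)$ words and $\Oh(c^3\log n)=\Oh(\log^2n)$ time. So evaluating $\sigma$ once at every element takes $\Oh(n+N\log^2n)=\Oh(n)$ time. We call this amount of work a \emph{pass}.

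\begin{definition}
The layers are \emph{good} if no element is slow and every level has fewer than $2c$ stragglers.
\end{definition}

By Lemma~\ref{lem:stragglers}, the number $u$ of stragglers in a level satisfies $\Ex\binom uc\le2$. Hence $\Pr[u\ge2c]\le2/\binom{2c}c\le2/\log^2N$. Also, $D_i$ contains a slow element with probability at most $2n_i^{1-c}\le2/\log^2N$. So the layers are good with probability $1-\Oh(1/\log n)$.

\begin{lemma}\label{lem:hints}
There is a randomised procedure using $\Oh(\log n)$ bits that reports at most one element of each cycle of $\sigma$. If the layers are good, then it reports an element of every cycle and takes $\Oh(n(\log\log n)^2)$ expected time.
\end{lemma}
\begin{proof}
The cycles meeting $E_h$ are handled in one pass, with one mark bit per element of $E_h$. For the others we report their minima, going through the levels $i=h-1,\ldots,0$. To \emph{test} $x$, we walk from $x$ until we reach an element that is at most $x$, and report $x$ if this element is $x$ itself. No element will be tested twice, so no cycle is reported twice. An element counts as visited once its cycle has been reported.

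We decide which elements to test using short hash values. Take a prime $P=\Theta(\log^3n)$, and let $g$ be a random polynomial with two coefficients whose values are reduced modulo $P$. Two distinct elements collide under $g$ with probability at most $2/P$. The \emph{signature} of $D_i$ consists of the sums $\sum_x g(x)^r$ in $\F_P$ for $r=0,\ldots,2c$, taken over the unvisited $x\in D_i$. It occupies $\Oh((\log\log n)^2)$ bits. If there are fewer than $2c$ unvisited elements, then the sum for $r=0$ is their number, and Newton's identities give the polynomial $F(z)=\prod_x(z-g(x))$.

On reaching $D_i$, we give up if the sum for $r=0$ is not one of $0,\ldots,2c-1$. Otherwise we compute $F$ from the signature, scan $D_i$, and test every $x$ with $F(g(x))=0$. Suppose that the layers are good. By induction, all cycles meeting $E_{i+1}$ have been reported when we reach $D_i$, so its unvisited elements are exactly its stragglers. All of them are tested, and so all cycles meeting $E_i$ get reported.

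We cannot hold all signatures at once. We therefore split the levels into $\Oh((\log\log n)^2)$ groups of at most $\lceil\log n/(\log\log n)^2\rceil$ consecutive levels, and keep signatures only for the current group $D_a,\ldots,D_{b-1}$. To initialise them, we add the contributions of all elements of these levels, then walk along all $E_b$-segments and subtract the elements met. This takes at most one pass per group. Whenever a cycle is reported, we traverse it and subtract its elements too, which takes at most one pass overall. The scans take $\Oh(Nc)=\Oh(n)$ time.

It remains to bound the cost of the tests for good layers. The stragglers on one cycle all lie in the same level, so there are fewer than $2c$ of them. Testing all stragglers thus takes at most $2c$ passes. As no element is slow, Lemma~\ref{lem:local} shows that a test from $D_i$ traverses at most $\ell=\Oh(c\log n)$ consecutive $E_i$-segments. Each segment is then traversed by at most $\ell$ such tests, so testing all of $D_i$ would take at most $\ell$ passes. An element that is not a straggler is tested only if it collides with a straggler of its level, which has probability at most $4c/P$. Over all levels, these tests take $\Oh(h\cdot c\log n\cdot c/P)=o(1)$ passes in expectation.
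\end{proof}

\begin{theorem}\label{thm:strict}
Given read-only access to $\log^{\Oh(1)}n$ random bits, an array of length $n$ can be permuted in $\Oh(n(\log\log n)^2)$ expected time using $\Oh(\log n)$ writable bits of extra space.
\end{theorem}
\begin{proof}
An attempt takes its layers from a fresh part of the string. Each coefficient is a block of $3\lceil\log n\rceil$ bits reduced modulo $p$, which changes their joint distribution by only $o(1)$ in total variation. The attempt runs the procedure of Lemma~\ref{lem:hints} without touching the array, and stops it if it exceeds four times the bound on its expected time. It succeeds if the lengths of the reported cycles sum to $N$. By Markov's inequality, this has probability at least $3/4-o(1)\ge1/2$.

After a success we run the procedure again with the same layers and the same $g$, this time rotating each reported cycle. We then apply $\rho_{h-1}^{-1},\ldots,\rho_0^{-1}$, which completes the application of $\pi'$. If $2\lceil\log n\rceil$ attempts fail, we apply $\pi'$ by testing every element for being the minimum of its cycle. This takes $\Oh(n^2)$ time and happens with probability at most $n^{-2}$.
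\end{proof}

\appendix

\section{Almost independent permutations}\label{app:layer}

The construction is a Feistel network~\cite{LubyR88}, analysed as by Naor and Reingold~\cite{NaorR99}, whose error is then reduced by composition as in~\cite{KaplanNR09}. We make every round an involution, so that it can be applied by swaps, and we add two rounds to handle sizes that are not squares.

\begin{proof}[Proof of Lemma~\ref{lem:layer}]
Write $\kappa=c\ell$ and $\eta=2\kappa/q$. Let $W$ consist of the first $q^2$ elements of $[m]$, and $W'$ of the last $q^2$ elements. View each as a $q\times q$ grid filled row by row. Since $m-q^2\le2q$, we have $W\cup W'=[m]$, and $W\setminus W'$ lies within the first two rows of $W$. For $f:[q]\to[q]$, define two involutions of a grid by
\[
H_f(u,v)=(u,\,f(u)-v),\qquad V_f(u,v)=(f(v)-u,\,v),
\]
where $u$ is the row, $v$ is the column, and the arithmetic is modulo $q$. Unprimed maps act on $W$ and primed maps act on $W'$, fixing the rest of $[m]$. Each can be applied by swaps, one row or column at a time, with $q$ evaluations of $f$. Put
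\[
G=V_{f_6}\circ V'_{f_5}\circ H'_{f_4}\circ V'_{f_3}\circ H'_{f_2}\circ V_{f_1}.
\]
Our permutation is the product of $4c$ independent copies of $G$. Both algorithmic properties follow at once, and it remains to prove uniformity.

Fix $s\le\kappa$, distinct $x_1,\ldots,x_s$ and distinct $y_1,\ldots,y_s$. We bound from below the probability that $G(x_j)=y_j$ for all $j$, using Observation~\ref{obs:adaptive} for each round function.

With probability at least $(1-\eta)(1-2\kappa/q)$, all points $V_{f_1}(x_j)$ lie in $W'$. The same holds for the points $V_{f_6}(y_j)$. Condition on both events. The map $H'_{f_2}$ keeps two points of the same row in different columns. For uniform $f_2$, it sends two points of different rows to the same column with probability $1/q$. So with probability at least $(1-\eta)(1-\kappa^2/(2q))$, the points $(u_j,v_j)=H'_{f_2}(V_{f_1}(x_j))$ lie in distinct columns. Symmetrically, the same bound holds for the points $(u'_j,v'_j)=V'_{f_5}(V_{f_6}(y_j))$ to lie in distinct rows.

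Given all four events, $G(x_j)=y_j$ holds for all $j$ provided that $f_3(v_j)=u_j+u'_j$ and $f_4(u'_j)=v_j+v'_j$. These conditions prescribe each of $f_3,f_4$ at $s$ distinct arguments, so they hold with probability at least $(1-\eta)^2q^{-2s}$. Moreover,
\[
q^{-2s}\ge m^{-s}\ge\frac{1-\kappa^2/(2m)}{m(m-1)\cdots(m-s+1)}.
\]
The total relative loss is at most $6\eta+4\kappa/q+\kappa^2/q+\kappa^2/(2m)\le18\kappa^2/q$. Since $\kappa=\Oh(\log^3m)$, this is at most $\delta=m^{-1/4}$ for large $m$. Thus $G$ is $(\kappa,\delta)$-uniform.

Let $T$ be the transition matrix of $G$ on $s$-tuples of distinct elements, and let $J$ be that of a uniform permutation. Both are doubly stochastic, and $T\ge(1-\delta)J$ entrywise. So $T=(1-\delta)J+\delta R$ for a doubly stochastic $R$. From $JR=RJ=J^2=J$ we get
\[
T^{4c}=(1-\delta^{4c})J+\delta^{4c}R^{4c}\ge(1-m^{-c})J. \qedhere
\]
\end{proof}

\section{Contracting a permutation}\label{app:contract}

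Cutting cycles into segments and continuing with the shortened cycles is a standard device in list ranking and parallel permuting, see for example~\cite{HagerupK95}. We combine it with the choice of leaders by hash values.

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Split $[n]$ into intervals $I_0,\ldots,I_{N-1}$ of length $K$, the last one possibly shorter. Draw independent random polynomials $g$ and $r$ with five coefficients. Select the element $e(j)=jK+(g(j)\bmod|I_j|)$ from $I_j$, and let $E$ be the set of selected elements. Every element is selected with probability at least $1/(2K)$. The map $e$, its inverse, and membership in $E$ can be computed in constant time.

We rotate all $E$-segments of $\pi$, in $\Oh(n)$ time. Next, order the elements lexicographically by the pairs $(r(x),x)$. From every $x\notin E$, walk along $\pi$ until reaching an element of $E$, a smaller element in this order, or $x$ itself. In the last case rotate the cycle of $x$. This rotates every cycle that misses $E$ exactly once. We have made at most $n$ swaps, and by Observation~\ref{obs:segments} it remains to apply $\pi_E$. Put $\pi'=e^{-1}\circ\pi_E\circ e$. A query to $\pi'$ is answered by traversing one segment, and the segments have total length at most $n$.

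We now bound the length of the walks. Let $Z$ be a sum of $4$-wise independent indicators with mean $\mu$. Then $\Ex(Z-\mu)^4\le\mu+3\mu^2$, so
\begin{equation}\label{eq:moment}
\Pr[Z=0]\le\min(1,4/\mu^2).
\end{equation}
Suppose that the walk from $x$ has not stopped after $s$ steps, where $1\le s<n$. Then $x,\pi(x),\ldots,\pi^s(x)$ are distinct. Let $Y$ consist of the last $s$ of these elements, and note that $Y$ does not depend on $g$ or $r$.

First, $Y$ misses $E$. The events $e(j)\in Y$ are $4$-wise independent, and their probabilities sum to at least $s/(2K)$. By~\eqref{eq:moment}, $Y$ misses $E$ with probability at most $16K^2/s^2$.

Second, no $y\in Y$ has $r(y)<r(x)$. Given $r(x)=a$, the events $r(y)<a$ are $4$-wise independent, and their probabilities sum to $sa/p$. Splitting the following sum at $a=\lceil2p/s\rceil$, we see that none of these events occurs with probability at most
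\[
\frac1p\Bigl(1+\sum_{a=1}^{p-1}\min\Bigl(1,\frac{4p^2}{s^2a^2}\Bigr)\Bigr)\le\frac4s+\frac2p\le\frac6s .
\]
The expected length of a walk is therefore at most $1+\sum_{s\le K^2}6/s+\sum_{s>K^2}16K^2/s^2=\Oh(\log K)$.
\end{proof}

\end{document}
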